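\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmstar}{Theorem}
\renewcommand{\thethmstar}{\Alph{thmstar}}
\newtheorem{corstar}[thmstar]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
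\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\rL}{\mathrm L}
\newcommand{\rE}{\mathrm E}
\newcommand{\ri}{\mathrm i}
\newcommand{\bB}{\mathbf B}
\newcommand{\ot}{\otimes}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\wt}{\widetilde}

\begin{document}

\begin{center}
\textbf{\LARGE Ultrastrong solidity of free Araki-Woods factors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We show that every free Araki-Woods factor $M=\Gamma(H_\RR,U_t)''$ is ultrastrongly solid: if $Q\subset M^\omega$ is diffuse, amenable and with expectation, then every subalgebra with expectation of $M$ that lies in $\cN_{M^\omega}(Q)''$ is amenable. This contains both the $\omega$-solidity and the strong solidity of these factors. It was previously known, through random matrix theory, for free group factors and under an entropy condition on the continuous core that holds when $U$ has absolutely continuous spectrum. We deduce it from the stronger statement that $\rL^2(M^\omega)$ is weakly contained in the coarse $\cN_{M^\omega}(Q)''$-$M$-bimodule. The proof uses neither random matrices nor free entropy. It rests on a dimension-free Hilbert-Schmidt estimate for Hankel operators on the full Fock space.
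\end{abstract}

\section{Introduction and statement of the main results}

Shlyakhtenko \cite{Sh97} attached to every orthogonal representation $U:\RR\to\mathcal O(H_\RR)$ a von Neumann algebra $\Gamma(H_\RR,U_t)''$ with a distinguished faithful normal state $\varphi_U$, the {\em free quasi-free state}. These {\em free Araki-Woods factors} are the free group factors when $U$ is trivial, and are of type ${\rm III}$ otherwise. This paper is about normalisers in their ultrapowers.

An inclusion of von Neumann algebras is {\em with expectation} if it admits a faithful normal conditional expectation. For $Q\subset M$, we write $\cN_M(Q)$ for the group of unitaries $u\in M$ with $uQu^*=Q$. We fix a non-principal ultrafilter $\omega$ on $\NN$ and denote by $M^\omega$ the Ocneanu ultrapower.

Ozawa's notion of solidity \cite{Oz04} has been strengthened in two directions. One calls $M$ {\em $\omega$-solid} if every $P\subset M$ with expectation such that $P'\cap M^\omega$ is diffuse is amenable. Extending \cite{Oz10}, Houdayer and Raum \cite[Theorem A]{HR15} derived this from property (AO), and so proved it for all free Araki-Woods factors. One calls $M$ {\em strongly solid} if $\cN_M(Q)''$ is amenable for every diffuse amenable $Q\subset M$ with expectation. This was proved for free group factors by Ozawa and Popa \cite{OP10} and for all free Araki-Woods factors by Boutonnet, Houdayer and Vaes \cite{BHV18}. See \cite{KW26} and \cite{Is26} for recent extensions of these two theorems to other algebras.

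The common strengthening of the two properties, in which $Q$ and its normaliser are both taken in $M^\omega$, is called {\em ultrastrong solidity} by Hayes, Jekel, Kunnawalkam Elayavalli and Nelson \cite{HJKN24}. For free group factors it follows from the solution of the Peterson-Thom conjecture, which combines $1$-bounded entropy with strong convergence of random matrices \cite{Hay22,BC22,BoC23,HJK25}. In \cite{HJKN24} it is established for every algebra whose continuous core has amenable Pinsker algebras, and in particular for $\Gamma(H_\RR,U_t)''$ when $U$ embeds in a multiple of the regular representation. This hypothesis on the core is a real restriction. For instance, when all convolution powers of the spectral measure of $U$ are singular, the finite corners of the core have no positive $1$-bounded entropy (see \cite{Hay18}). Our main result removes all assumptions on $U$.

\begin{thmstar}\label{thm:A}
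Let $M=\Gamma(H_\RR,U_t)''$, where $U$ is an arbitrary orthogonal representation of $\RR$ on a separable real Hilbert space. Then $M$ is ultrastrongly solid. That is, if $Q\subset M^\omega$ is diffuse, amenable and with expectation, then every von Neumann subalgebra $P\subset M\cap\cN_{M^\omega}(Q)''$ that is with expectation in $M$ is amenable.
\end{thmstar}

Taking $Q\subset M$ gives strong solidity. If $P'\cap M^\omega$ is diffuse, it contains a diffuse abelian subalgebra $Q$ with expectation by \cite[Theorem 2.3]{HR15}, so we also recover $\omega$-solidity. Theorem \ref{thm:A} shows moreover that when $M$ is non-amenable, no intermediate algebra $M\subset N\subset M^\omega$ with expectation has a Cartan subalgebra. Unlike $\omega$-solidity, the conclusion is not a consequence of property (AO): the factor $\rL(\ZZ^2\rtimes{\rm SL}_2(\ZZ))$ has property (AO) \cite{Oz09} and a Cartan subalgebra. Ultrafilters on arbitrary sets, which are allowed in \cite{HJKN24}, are covered by Remark \ref{rem:ultrafilters}. For their class of algebras, the authors of \cite{HJKN24} also treat weak and iterated normalisers and the Peterson-Thom property. We do not extend those further results.

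Theorem \ref{thm:A} follows from a norm inequality that involves all of $\cN_{M^\omega}(Q)''$, which is usually far from amenable, and not just its intersection with $M$. In this inequality, amenability of $Q$ may be replaced by diffuseness of the asymptotic centraliser $Q_\omega$. We denote by $J$ the modular conjugation.

\begin{thmstar}\label{thm:B}
Let $M$ be as in Theorem \ref{thm:A} and let $Q\subset M^\omega$ be with expectation. Assume that $Q$ is diffuse and amenable, or that $Q$ has separable predual and $Q_\omega$ is diffuse. Put $N=\cN_{M^\omega}(Q)''$. Then
\begin{equation}\label{eq:main}
\Bigl\|\sum_{i=1}^n x_i\,Jy_iJ\Bigr\|_{\bB(\rL^2(M^\omega))}\le\Bigl\|\sum_{i=1}^n x_i\ot Jy_iJ\Bigr\|_{\min}
\qquad\text{for all }x_i\in N,\ y_i\in M.
\end{equation}
Equivalently, the $N$-$M$-bimodule $\rL^2(M^\omega)$ is weakly contained in the coarse bimodule.
\end{thmstar}

To our knowledge, Theorem \ref{thm:B} is new even for free group factors, and for them it gives the first proof of ultrastrong solidity that does not use random matrices.

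The proof is modelled on a familiar fact about trees, used for equivalence relations by Adams \cite{Ad90}: three ends determine a vertex, so an infinite group acting freely fixes at most two ends. The part of a geodesic segment is played by a Hankel operator $\gamma(x)$ on the Fock space, associated with $x\in M$. The part of the branch points is played by a {\em defect}, which is a nonlinear expression in such operators. We bound the Hilbert-Schmidt norm of the defect in terms of $\|x\|_\varphi$ alone, so that it stays compact in the ultrapower. For normalising unitaries the defect commutes with a diffuse algebra and must vanish. This leads to a Haagerup type inequality, and then to \eqref{eq:main}. Section \ref{sec:B} contains the details.

Houdayer and Raum also proved that for weakly mixing $U$, only the scalars in $M$ commute with a nontrivial subalgebra of the centraliser $(M^\omega)^{\varphi_U^\omega}$ \cite[Theorem 4.4]{HR15}. Together with \cite{BH16}, Theorem \ref{thm:A} gives a version of this for normalisers. Let $M_{\rm ap}\subset M$ be the free Araki-Woods algebra of the almost periodic part of $U$.

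\begin{corstar}\label{cor:C}
Let $M$ be as in Theorem \ref{thm:A}, and let $Q\subset M^\omega$ be diffuse, amenable and globally invariant under the modular group of $\varphi_U^\omega$. Then $M\cap\cN_{M^\omega}(Q)''$ is an amenable subalgebra of $M_{\rm ap}$. In particular, it equals $\CC1$ if $U$ is weakly mixing.
\end{corstar}

Theorem \ref{thm:A} and Corollary \ref{cor:C} are derived in Section \ref{sec:A}.

\section{Preliminaries}

Inner products are linear in the first variable, and $\odot$ is the algebraic tensor product. An operator on $\cH$ also acts diagonally on $\cH^d$, under the same name, and linear maps are applied to matrices entrywise. For a positive operator $a$ with support projection $\supp(a)$ and for $\operatorname{Re}z\ge0$, we define $a^z$ to be zero on $\ker a$. We put $\|x\|_\varphi=\varphi(x^*x)^{1/2}$, and $\|Z\|_\varphi^2=\sum_{i,j}\|z_{ij}\|_\varphi^2$ for a finite matrix $Z=(z_{ij})$. We often use Douglas's lemma: if $bb^*\le c^2aa^*$, then $b=aC$ for some $C$ with $\|C\|\le c$.

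\subsection{Free Araki-Woods factors}

We refer to \cite{Sh97} and \cite[Section 2.2]{HR15} for this subsection. Let $H$ be the complexification of $H_\RR$, with conjugation $J_H$. Define the positive operator $D$ by $D^{\ri t}=U_{-t}$, and put $S=J_HD^{1/2}$ and $F=S^*=J_HD^{-1/2}$. On the dense subspace
\[
H_0=\bigcup_{c>0}1_{[-c,c]}(\log D)H,
\]
the maps $S$ and $F$ are antilinear involutions that commute with $D^{\ri t}$.

Let $\cF=\CC\Omega\oplus\bigoplus_{n\ge1}H^{\ot n}$ be the full Fock space and $P_\Omega$ the projection onto $\CC\Omega$. The left and right creation operators are denoted by $\ell(\xi)$ and $r_0(\xi)$. Let $\cP$ be the unital $*$-algebra generated by the operators $W(\xi)=\ell(\xi)+\ell(S\xi)^*$, $\xi\in H_0$. Then $M=\Gamma(H_\RR,U_t)''$ is $\cP''$, and $\varphi=\varphi_U$ is the vector state of $\Omega$. The algebra $\cP$ is spanned by the Wick words
\begin{equation}\label{eq:wick}
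W(\xi_1\ot\cdots\ot\xi_n)=\sum_{k=0}^n\ell(\xi_1)\cdots\ell(\xi_k)\,\ell(S\xi_{k+1})^*\cdots\ell(S\xi_n)^*,\qquad \xi_i\in H_0.
\end{equation}
The modular objects of $\varphi$ satisfy
\[
\Delta^{\ri t}=\bigoplus_{n\ge0}(D^{\ri t})^{\ot n},\qquad J\Delta^{1/2}(\xi_1\ot\cdots\ot\xi_n)=S\xi_n\ot\cdots\ot S\xi_1 .
\]
The $*$-algebra $\cR=J\cP J$ is $\sigma$-weakly dense in $M'$ and is generated by $1$ and the operators
\[
R(\eta)=r_0(\eta)+r_0(F\eta)^*,\qquad\eta\in H_0.
\]

\subsection{Hankel operators}

\begin{definition}
A {\em creation system} is a linear map $r:H\to\bB(\cF)$ such that
\begin{equation}\label{eq:system}
r(\eta)^*r(\eta')=\langle\eta',\eta\rangle1,\qquad r(\eta)+r(F\eta)^*=R(\eta),\qquad\Delta^{\ri t}r(\eta)\Delta^{-\ri t}=r(D^{\ri t}\eta),
\end{equation}
where $\eta\in H_0$ in the second identity. For an orthonormal basis $(e_k)$ of $H$, we put
\[
\Theta_r(x)=\sum_kr(e_k)\,x\,r(e_k)^*,\qquad\gamma_r(x)=x-\Theta_r(x).
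\]
For $x\in M$, we call $\gamma_r(x)$ the {\em Hankel operator} of $x$.
\end{definition}

The map $\Theta_r$ is a normal, possibly non-unital, $*$-endomorphism of $\bB(\cF)$. It does not depend on the basis, it commutes with $\Ad\Delta^{\ri t}$, and $\Theta_r(x)r(\eta)=r(\eta)x$. Since $M$ commutes with $R(\eta)$, we obtain
\begin{equation}\label{eq:hankel}
\gamma_r(x)r(\eta)=xr(\eta)-r(\eta)x=r(F\eta)^*\gamma_r(x)\qquad(x\in M,\ \eta\in H_0).
\end{equation}
For $r=r_0$ and trivial $U$, these commutators come from Voiculescu's dual systems \cite{Vo98}, and they are studied as analogues of Hankel operators in \cite{Mi21}. As $\gamma_{r_0}(ab^*)=aP_\Omega b^*$ whenever $a$ and $b$ are products of left creation operators, \eqref{eq:wick} gives
\begin{equation}\label{eq:cut}
\gamma_{r_0}(W(\xi_1\ot\cdots\ot\xi_n))=\sum_{k=0}^n\bigl\langle\,\cdot\,,J\Delta^{1/2}(\xi_{k+1}\ot\cdots\ot\xi_n)\bigr\rangle\,\xi_1\ot\cdots\ot\xi_k .
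\end{equation}

We need a creation system that commutes with a diffuse subalgebra. In the language of trees, the next lemma moves the root to an end.

\begin{lemma}\label{lem:end}
Let $\xi_0\in H_\RR$ be a $U$-invariant unit vector and put $A=W(\xi_0)''\subset M^\varphi$. There are a unitary $u\in A$ and a creation system $r$ with the following properties.
\begin{enumerate}
\item[{\rm(i)}] Every $r(\eta)$ commutes with $A$, and $\Theta_r(b)=b$ for all $b\in A$.
\item[{\rm(ii)}] The creation systems $r_j(\eta)=u^{-j}r_0(\eta)u^j$ satisfy $r_j(\eta)=r(\eta)$ for $\eta\perp\xi_0$, and $r_j(\xi_0)\to r(\xi_0)$ $*$-strongly as $j\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $[W(\xi_0),r_0(\eta)]=\langle\eta,\xi_0\rangle P_\Omega$. So $r_0(\eta)$ commutes with $A$ if $\eta\perp\xi_0$. The Fock space $\cF_0$ of $\CC\xi_0$ reduces $A$ and $r_0(\xi_0)$, and these commute on $\cF_0^\perp$.

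Identify $\cF_0$ with the odd functions in $\rL^2(\mathbb T)$ through $\xi_0^{\ot k}\mapsto(z^{k+1}-\bar z^{k+1})/\sqrt2$. Then $W(\xi_0)$ is multiplication by $z+\bar z$, and $r_0(\xi_0)f=zP_+f+\bar zP_-f$, where $P_\pm$ project onto the positive and negative frequencies. Put $u=\exp(\ri\arccos(W(\xi_0)/2))$. It multiplies by $z$ on the upper half circle and by $\bar z$ on the lower one. Write $f=f_1+f_2$ according to these two arcs, so that $u^jf=z^jf_1+\bar z^jf_2$. As $j\to\infty$, we have $\|P_+u^jf-z^jf_1\|\to0$ and $\|P_-u^jf-\bar z^jf_2\|\to0$. Hence $\|r_0(\xi_0)u^jf-u^{j+1}f\|\to0$. Thus $r_j(\xi_0)\to u$ strongly on $\cF_0$, and the convergence is $*$-strong because $u$ is unitary.

Let $r$ be the limit of the $r_j$. It satisfies \eqref{eq:system} and commutes with $A$. Finally, $r(\xi_0)r(\xi_0)^*=r_0(\xi_0)r_0(\xi_0)^*+P_\Omega$, so $\Theta_r(1)=1$ and $\Theta_r(b)=b$ for $b\in A$.
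\end{proof}

\subsection{Ultraproduct von Neumann algebras}

Recall that $M^\omega=\cM^\omega(M)/\mathcal I_\omega(M)$. Here $\mathcal I_\omega(M)$ consists of the bounded sequences that tend to $0$ $*$-strongly along $\omega$, and $\cM^\omega(M)$ is its idealiser in $\ell^\infty(\NN,M)$. The state $\varphi^\omega((x_n)^\omega)=\lim_\omega\varphi(x_n)$ is faithful and normal. We regard $\rL^2(M^\omega)$ as the closure of $\{(x_n\Omega)_\omega:(x_n)\in\cM^\omega(M)\}$ in the Hilbert space ultrapower $\cF^\omega$. A bounded sequence $(T_n)$ of operators on $\cF$ induces an operator $(T_n)_\omega$ on $\cF^\omega$. For $y\in M$, the right action $JyJ$ on $\rL^2(M^\omega)$ is induced by the constant sequence $JyJ$. We use the following facts.

\begin{enumerate}
\item[(U1)] A bounded sequence with $\lim_\omega\|[x_n,\varphi]\|=0$ belongs to $\cM^\omega(M)$. For $x=(x_n)^\omega\in M^\omega$, we have $\|[x,\varphi^\omega]\|=\lim_\omega\|[x_n,\varphi]\|$. See \cite[Proposition 2.2]{HR15} and \cite[Lemma 4.36]{AH14}.

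\item[(U2)] We have $\sigma_t^{\varphi^\omega}((x_n)^\omega)=(\sigma_t^\varphi(x_n))^\omega$. Let $\cM_{\rm b}$ be the $*$-algebra of bounded sequences $(x_n)$ for which the $\sigma^\varphi$-spectra of all the $x_n$ lie in one compact set. Then $\cM_{\rm b}\subset\cM^\omega(M)$, and its image is $\sigma$-weakly dense in $M^\omega$. See \cite[Theorem 4.1, Proposition 4.11, Lemma 4.13]{AH14}.

\item[(U3)] If $M$ is a factor of type ${\rm III}_1$, then all faithful normal states on $M^\omega$ are unitarily conjugate, and $(M^\omega)^{\varphi^\omega}$ is a ${\rm II}_1$ factor \cite[Theorem 4.20, Proposition 4.24]{AH14}.

\item[(U4)] Let $\Phi_{j,n}:\cU(M)\to[0,\infty)$ be functions, for $j,n\in\NN$. Suppose that for every $m$ there are unitaries $u_n$ with $\lim_\omega\Phi_{j,n}(u_n)<1/m$ for all $j\le m$. Then there are unitaries $u_n$ with $\lim_\omega\Phi_{j,n}(u_n)=0$ for all $j$. This is the usual diagonal argument \cite[Lemma A.1]{Ki06}.
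\end{enumerate}

Unitaries and projections of $M^\omega$ lift to sequences of unitaries and projections.

For a $\sigma$-finite von Neumann algebra $Q$, the {\em asymptotic centraliser} $Q_\omega\subset Q'\cap Q^\omega$ consists of the classes of the bounded sequences with $\lim_\omega\|[x_n,\chi]\|=0$ for all $\chi\in Q_*$ \cite{Co74}. Automorphisms of $Q$ act on it coordinatewise. The $\sigma$-weak limit $\rE_\omega:Q_\omega\to\cZ(Q)$ is faithful, normal and tracial.

\subsection{Exactness}

The norm closure $C$ of $\cR$ is exact, because it lies in the nuclear C$^*$-algebra generated by $r_0(H)$. By Kirchberg's theorem \cite[Theorem 9.3.1]{BO08}, it has property C: for every C$^*$-algebra $E$, the canonical map $E^{**}\odot C^{**}\to(E\ot_{\min}C)^{**}$ is continuous for the minimal norm. Since the weak closures of $E$ and $C$ in a representation are direct summands of their biduals, we get the following.

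\begin{lemma}\label{lem:exact}
Let $\cD\subset M^\omega$ be a unital $*$-subalgebra. If \eqref{eq:main} holds for all $x_i\in\cD$ and $y_i\in\cP$, then it holds for all $x_i\in\cD''$ and $y_i\in M$.
\end{lemma}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

\subsection{Preliminaries on defects}

\begin{definition}
Let $\rho,\sigma,T$ be bounded operators on a Hilbert space, with $\rho,\sigma\ge0$ and $T\sigma T^*\le c^2\sigma$ for some $c\ge0$. Choose a bounded operator $C$ with $T\sigma^{1/2}=\sigma^{1/2}C$. For $0<s<1/2$, the {\em defect} of the triple is
\[
\delta_s(\rho,\sigma,T)=\rho^s\sigma^{1/2-s}C-T\rho^s\sigma^{1/2-s}.
\]
\end{definition}

Two choices of $C$ differ by an operator with range in $\ker\sigma$, so the defect does not depend on the choice. One can always take $\|C\|\le c$. This has three consequences.

\begin{enumerate}
\item[(D1)] The defect commutes with every unitary that commutes with $\rho$, $\sigma$ and $T$. It is compatible with restriction to subspaces that reduce these three operators.
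\item[(D2)] If a bounded net of triples with a common constant $c$ converges $*$-strongly, then the defects converge weakly to the defect of the limit.
\item[(D3)] For a bounded sequence of triples with a common constant $c$, the defect of the ultraproduct is the ultraproduct of the defects.
\end{enumerate}
For (D2), note that positive powers of $\rho$ and $\sigma$ converge strongly, so every weak cluster point of the operators $C$ is an admissible choice for the limit.

The next lemma is a stability estimate for the monotonicity of relative entropy. Comparing resolvents of a relative modular operator is Petz's method \cite{Pe86}, which was made quantitative in \cite{CV20}. What we need is a bound that does not involve $\Tr(\rho)$ or $\Tr(\sigma)$.

\begin{lemma}\label{lem:petz}
Let $\cB$ be a von Neumann algebra with a faithful normal semifinite trace $\Tr$, let $\Theta$ be a normal $*$-endomorphism of $\cB$, and put $P=1-\Theta(1)$. Let $m\ge0$ and let $\rho,\sigma\in\cB_+$ have finite trace. Assume that for $a\in\{\rho,\sigma\}$,
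\[
\Tr(a\Theta(y))\le\Tr(ay)\quad\text{for all }y\in\cB_+,\qquad\text{and}\qquad\Tr(aP)\le m .
\]
Then $V(y\sigma^{1/2})=\Theta(y)\sigma^{1/2}$ defines a contraction of $\rL^2(\cB)\supp(\sigma)$, and
\[
\|(V-1)\rho^s\sigma^{1/2-s}\|_2\le c_s\sqrt m\qquad(0<s<1/2),
\]
where $c_s$ depends only on $s$.
\end{lemma}

\begin{proof}
Put $\xi=\sigma^{1/2}$. We have $\|\Theta(y)\xi\|_2^2=\Tr(\sigma\Theta(y^*y))\le\|y\xi\|_2^2$, so $V$ is a contraction.

Left multiplication by $\rho$ and right multiplication by $\sigma$ are commuting positive operators on $\rL^2(\cB)\supp(\sigma)$, and the second is injective. Let $\nabla$ be their quotient. It is bounded on each of the reducing subspaces $\rL^2(\cB)1_{[\varepsilon,\infty)}(\sigma)$. It follows that $\cB\xi$ is a core for $\nabla^{1/2}$, and $\nabla^{1/2}(y\xi)=\rho^{1/2}y\supp(\sigma)$.

For $\lambda>0$, consider
\[
\mathcal E(\zeta)=\|\nabla^{1/2}\zeta\|_2^2+\lambda\|\xi-\zeta\|_2^2,\qquad\zeta_\lambda=\lambda(\nabla+\lambda)^{-1}\xi .
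\]
Completing the square gives
\begin{equation}\label{eq:square}
\mathcal E(\zeta)=\mathcal E(\zeta_\lambda)+\|(\nabla+\lambda)^{1/2}(\zeta-\zeta_\lambda)\|_2^2\ge\mathcal E(\zeta_\lambda)+\lambda\|\zeta-\zeta_\lambda\|_2^2 .
\end{equation}
Let $y\in\cB\supp(\sigma)$. Since $1-\Theta(y)=\Theta(1-y)+P$ and $P\Theta(\cB)=0$, we have
\begin{align*}
\mathcal E(\Theta(y)\xi)&\le\Tr(\rho\Theta(yy^*))+\lambda\|\Theta(1-y)\xi\|_2^2+\lambda\Tr(\sigma P)\le\mathcal E(y\xi)+\lambda m,\\
\mathcal E((\Theta(y)+P)\xi)&\le\Tr(\rho\Theta(yy^*))+\Tr(\rho P)+\lambda\|\Theta(1-y)\xi\|_2^2\le\mathcal E(y\xi)+m .
\end{align*}
Apply \eqref{eq:square} to the two left-hand sides and let $y\xi\to\zeta_\lambda$ in the graph norm of $\nabla^{1/2}$. This yields
\[
\|V\zeta_\lambda-\zeta_\lambda\|_2^2\le m,\qquad\|V\zeta_\lambda+P\xi-\zeta_\lambda\|_2^2\le m/\lambda .
\]
As $V\xi=\xi-P\xi$ and $\|P\xi\|_2^2\le m$, we get $\|(V-1)(\xi-\zeta_\lambda)\|_2\le\min(2,\lambda^{-1/2})\sqrt m$. Finally,
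\[
\rho^s\sigma^{1/2-s}=\nabla^s\xi=\frac{\sin\pi s}{\pi}\int_0^\infty\lambda^{s-1}(\xi-\zeta_\lambda)\,d\lambda,
\]
and $\lambda^{s-1}\min(2,\lambda^{-1/2})$ is integrable on $(0,\infty)$.
\end{proof}

\subsection{A Hilbert-Schmidt estimate for Hankel operators}

If $U$ is trivial, Lemma \ref{lem:petz} applies directly to $\bB(\cF)$ and $\Theta_{r_0}$. In general we first add a real variable, as in the construction of the continuous core.

Let $\mathsf q$ be multiplication by the variable $q$ on $\rL^2(\RR,dq)$ and let $\mathsf p=-\ri\,d/dq$, so that $e^{\ri t\mathsf q}\mathsf pe^{-\ri t\mathsf q}=\mathsf p-t$. Define $L$ on $\cF\ot\rL^2(\RR)$ by $e^{\ri tL}=\Delta^{\ri t}\ot e^{\ri t\mathsf q}$. For a creation system $r$, put
\[
\wt r(\eta)=r(D^{\ri\mathsf p}\eta).
\]
By this we mean the operator that is decomposable in the spectral representation of $\mathsf p$, with fibre $r(D^{\ri\tau}\eta)$ at $\tau\in\RR$. By \eqref{eq:system}, we have $\wt r(\eta)^*\wt r(\eta')=\langle\eta',\eta\rangle1$, and $\wt r(\eta)$ commutes with $e^{\ri tL}$.

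For a matrix $Z$ over $M$ with $d$ rows and a real function $f\in C_c(\RR)$, define a positive operator on $\cF^d\ot\rL^2(\RR)$ by
\begin{equation}\label{eq:rho}
\rho_f(Z)=(\gamma_r(Z)\ot1)\,f(L)^2\,(\gamma_r(Z)\ot1)^* .
\end{equation}
By \eqref{eq:hankel}, the operator $X=(\gamma_r(Z)\ot1)f(L)$ satisfies $\wt r(\eta)^*X=X\wt r(F\eta)$ for $\eta\in H_0$. Hence
\[
\wt r(\eta)^*\rho_f(Z)\wt r(\eta)\le\|F\eta\|^2\rho_f(Z).
\]
So all the defects below are defined, with the common constant $c=\|F\eta\|$.

Let $\cB=\bB(\cF^d)\mathbin{\overline\ot}\rL^\infty(\RR)$, where $\rL^\infty(\RR)$ is generated by $\mathsf q$. We equip it with the trace
\[
\Tr(y)=\int_\RR\Tr_{\cF^d}(y(q))\,e^{-q}\,dq .
\]
Put $\wt\Theta(y)=\sum_k\wt r_0(e_k)\,y\,\wt r_0(e_k)^*$. We have $\wt\Theta(y_0\ot1)=\Theta_{r_0}(y_0)\ot1$ and $\wt\Theta(ye^{\ri tL})=\wt\Theta(y)e^{\ri tL}$. Identifying $\bigoplus_{k\ge n}H^{\ot k}$ with $\cF\ot H^{\ot n}$, we deduce that
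\begin{equation}\label{eq:iterate}
\wt\Theta^n(y_0\ot e^{\ri t\mathsf q})=\bigl(y_0\ot(D^{\ri t})^{\ot n}\bigr)\ot e^{\ri t\mathsf q},
\end{equation}
where the first factor is zero on tensors of length less than $n$. In particular, $\wt\Theta$ is a normal $*$-endomorphism of $\cB$.

\begin{lemma}\label{lem:green}
Take $r=r_0$ and let $Z=(z_{ij})$ have entries in $\cP$. Put $f_1(q)=f(q)e^{-q/2}$ and $\zeta_j=(z_{ij}\Omega)_i\ot f_1\in\cF^d\ot\rL^2(\RR)$. Then $\rho_f(Z)\in\cB$ has finite trace, and
\begin{equation}\label{eq:green}
\Tr(\rho_f(Z)y)=\sum_j\sum_{n\ge0}\langle\wt\Theta^n(y)\zeta_j,\zeta_j\rangle\qquad(y\in\cB).
\end{equation}
Consequently, $\rho_f(Z)$ satisfies the assumptions of Lemma \ref{lem:petz} with $m=\|f_1\|_2^2\|Z\|_\varphi^2$.
\end{lemma}

\begin{proof}
By polarisation, we may assume that $Z$ is a single element $z\in\cP$. Let $\Xi=\sum_\alpha\xi_\alpha\ot\xi'_\alpha\in\cF\odot\cF$ be obtained from $z\Omega$ by cutting every elementary tensor in two in all possible ways. The component of $\Xi$ in $\cF\ot H^{\ot n}$ is the projection of $z\Omega$ onto $\bigoplus_{k\ge n}H^{\ot k}$. By \eqref{eq:cut} and $J\Delta J=\Delta^{-1}$, the operator $X=(\gamma_{r_0}(z)\ot1)f(L)\in\cB$ is given by
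\[
X(q)=\sum_\alpha\bigl\langle\,\cdot\,,Jf(q-\log\Delta)\Delta^{1/2}\xi'_\alpha\bigr\rangle\,\xi_\alpha .
\]
It has bounded rank and compact support in $q$, so $XX^*$ has finite trace.

The sum in \eqref{eq:green} is finite, and so both sides are normal in $y$. It therefore suffices to take $y=y_0\ot e^{\ri t\mathsf q}$. For $l\in\RR$, a change of variable gives
\[
\int_\RR e^{\ri tq}f(q-l)^2e^{l}e^{-q}\,dq=e^{\ri tl}\langle e^{\ri t\mathsf q}f_1,f_1\rangle .
\]
Thus
\[
\Tr(X^*yX)=\int_\RR e^{\ri tq}\bigl\langle(y_0\ot f(q-\log\Delta)^2\Delta)\Xi,\Xi\bigr\rangle e^{-q}\,dq
=\langle(y_0\ot\Delta^{\ri t})\Xi,\Xi\rangle\,\langle e^{\ri t\mathsf q}f_1,f_1\rangle .
\]
By \eqref{eq:iterate}, this is the right-hand side of \eqref{eq:green}. The last assertion follows because \eqref{eq:green} gives $\Tr(\rho_f(Z)(y-\wt\Theta(y)))=\sum_j\langle y\zeta_j,\zeta_j\rangle$.
\end{proof}

For $h\in C_c(\RR)$, we write $\iota_h$ for the map $\xi\mapsto\xi\ot h$.

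\begin{proposition}\label{prop:HS}
Let $r$ be $r_0$ or the creation system of Lemma \ref{lem:end}. Let $0<s<1/2$ and let $f,h\in C_c(\RR)$ be real. There is a constant $K$, depending only on $s$, $f$ and $h$, such that
\begin{equation}\label{eq:HS}
\bigl\|\delta_s\bigl(\rho_f(Z),\rho_f(Z'),\wt r(\eta)^*\bigr)\,\iota_h\bigr\|_{\HS}\le K\|\eta\|\max(\|Z\|_\varphi,\|Z'\|_\varphi)
\end{equation}
for all $\eta\in H_0$ and all matrices $Z,Z'$ over $M$ with the same number of rows.
\end{proposition}

\begin{proof}
First let $r=r_0$ and let $Z,Z'$ have entries in $\cP$. Write $\rho=\rho_f(Z)$, $\sigma=\rho_f(Z')$ and $T=\wt r_0(\eta)^*$, and choose $C$ with $T\sigma^{1/2}=\sigma^{1/2}C$. Put
\[
y_\varepsilon=\rho^s\sigma^{-s}1_{[\varepsilon,\infty)}(\sigma)\in\cB,\qquad X_\varepsilon=(\wt\Theta(y_\varepsilon)-y_\varepsilon)\sigma^{1/2}.
\]
As $\varepsilon\to0$, we have $y_\varepsilon\sigma^{1/2}\to\rho^s\sigma^{1/2-s}$ both in operator norm and in $\rL^2(\cB)$. Since $T\wt\Theta(y)=yT$, we get
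\[
TX_\varepsilon=y_\varepsilon\sigma^{1/2}C-Ty_\varepsilon\sigma^{1/2}\longrightarrow\delta_s(\rho,\sigma,T)
\]
in operator norm. By Lemmas \ref{lem:petz} and \ref{lem:green}, $\lim_\varepsilon\|X_\varepsilon\|_2\le c_s\|f_1\|_2\max(\|Z\|_\varphi,\|Z'\|_\varphi)$. Moreover,
\[
\|X_\varepsilon\iota_h\|_{\HS}^2=\int_\RR\|X_\varepsilon(q)\|_{\HS}^2\,h(q)^2\,dq\le\sup_q\bigl(e^qh(q)^2\bigr)\,\|X_\varepsilon\|_2^2 .
\]
The Hilbert-Schmidt norm is weakly lower semicontinuous, so \eqref{eq:HS} follows. By Kaplansky's density theorem and (D2), it extends to matrices over $M$.

Now take $u$, $r_j$ and $r$ from Lemma \ref{lem:end}. Since $u$ commutes with $\Delta$, the triple built from $r_j,Z,Z'$ is conjugate by $u^j\ot1$ to the triple built from $r_0,u^jZu^{-j},u^jZ'u^{-j}$. Also, $\Ad u$ preserves $\|\cdot\|_\varphi$. So \eqref{eq:HS} holds for every $r_j$. By Lemma \ref{lem:end}(ii), $\gamma_{r_j}(x)\to\gamma_r(x)$ and $\wt r_j(\eta)\to\wt r(\eta)$ $*$-strongly, and we apply (D2) again.
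\end{proof}

\subsection{The normaliser of a semicircular subalgebra}

We now prove Theorem \ref{thm:B} for one particular subalgebra. The general case will be reduced to this one.

\begin{theorem}\label{thm:special}
Let $\xi_0\in H_\RR$ be a $U$-invariant unit vector, let $A=W(\xi_0)''$, and let $\cD$ be the linear span of $\cN_{M^\omega}(A)$. Then \eqref{eq:main} holds for all $x_i\in\cD$ and $y_i\in\cP$.
\end{theorem}

\begin{proof}
Let $r$ be the creation system of Lemma \ref{lem:end}, and write $\Theta=\Theta_r$.

\medskip\noindent
\textbf{Step 1: Hankel operators in the ultrapower.}
Put $E_c=1_{[-c,c]}(\log\Delta)$, and let $\cH\subset\cF^\omega$ be the closure of the union of the ranges of the projections $(E_c)_\omega$. If $x\in M$ has $\sigma^\varphi$-spectrum in $[-c',c']$, then $x$ and $\Theta(x)$ map $E_c\cF$ into $E_{c+c'}\cF$. We can therefore define a von Neumann algebra
\[
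\mathfrak M=\bigl\{(x_n)_\omega\oplus(\Theta(x_n))_\omega:(x_n)\in\cM_{\rm b}\bigr\}''\subset\bB(\cH)\oplus\bB(\cH).
\]
Let $\pi_0,\pi_1$ be its two coordinate representations, and put $\gamma=\pi_0-\pi_1$. The constant sequences $r(\eta)$, $R(\eta)$ and $b\in A$ also act on $\cH$, and we keep their names. By normality, $\pi_0(\mathfrak M)$ commutes with $\cR$, and \eqref{eq:hankel} becomes
\begin{equation}\label{eq:hankel2}
\gamma(z)r(\eta)=\pi_0(z)r(\eta)-r(\eta)\pi_0(z)=r(F\eta)^*\gamma(z)\qquad(z\in\mathfrak M,\ \eta\in H_0).
\end{equation}

The subspace $\cH\ot\rL^2(\RR)$ of $(\cF\ot\rL^2(\RR))^\omega$ reduces the ultrapower of $f(L)$. Indeed, on $E_c\cF\ot\rL^2(\RR)$ the operator $f(L)$ is a norm limit of finite sums of operators $f'(\log\Delta)\ot f''(\mathsf q)$. This subspace also reduces the ultrapower of $\wt r(\eta)$, because $\tau\mapsto r(D^{\ri\tau}\eta)$ is norm continuous, and the restriction is again decomposable with fibres $r(D^{\ri\tau}\eta)$. So \eqref{eq:rho} defines an operator $\rho_f(Z)$ on $\cH^d\ot\rL^2(\RR)$ for every matrix $Z$ over $\mathfrak M$.

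{\em The estimate \eqref{eq:HS} holds for matrices over $\mathfrak M$}, where now $\|z\|_\varphi=\|\pi_0(z)\Omega\|$. For entries coming from $\cM_{\rm b}$, this follows from (D3), (D1) and the inequality $\|(T_n)_\omega\|_{\HS}\le\lim_\omega\|T_n\|_{\HS}$. The general case follows from Kaplansky's density theorem and (D2).

By (U2), the closure of $\pi_0(\mathfrak M)\Omega$ is $\rL^2(M^\omega)$, and restriction to this subspace is a normal surjection $\mathfrak M\to M^\omega$. We identify $M^\omega$ with the corresponding direct summand of $\mathfrak M$. Then $\pi_0$ and $\pi_1$ are possibly non-unital representations of $M^\omega$, and $\pi_0$ restricts to the standard representation on $\rL^2(M^\omega)$. For $b\in A$, we have $\Theta(b)=b$, so the constant sequence $b$ gives the element $b\oplus b$ of $\mathfrak M$. Its component in the summand $M^\omega$ is $b$. Hence $\gamma(bxb')=b\gamma(x)b'$ for $x\in M^\omega$ and $b,b'\in A$. In particular,
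\begin{equation}\label{eq:twist}
\gamma(g)\,b=(gbg^*)\,\gamma(g)\qquad(g\in\cN_{M^\omega}(A),\ b\in A).
\end{equation}
Let $\cH_A\subset\cH$ be the largest $A$-invariant subspace on which $A$ acts normally. It contains $\rL^2(M^\omega)$. It reduces every operator $y$ that satisfies $yb=\alpha(b)y$ for some $\alpha\in\Aut(A)$ and all $b\in A$. So it reduces $r(H)$, $\pi_0(\cD)$ and $\gamma(\cD)$.

\medskip\noindent
\textbf{Step 2: The defects vanish.}
Fix $g_1,\dots,g_d\in\cN_{M^\omega}(A)$. Let $Z_1$ be the column with entries $g_i$, and let $Z_2=1_d\ot(g_1\ \cdots\ g_d)$. Both have $d$ rows. Choose a Haar unitary $w\in A$ and put
\[
w_n=\operatorname{diag}(g_1w^ng_1^*,\dots,g_dw^ng_d^*)\in\mathbb M_d(A).
\]
The algebra $A\ot1$ commutes with $f(L)$ and $\wt r(\eta)$. By \eqref{eq:twist}, $w_n\ot1$ therefore commutes with $\rho_f(Z_1)$, $\rho_f(Z_2)$ and $\wt r(\eta)^*$. By (D1), it commutes with
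\[
\delta=\delta_s\bigl(\rho_f(Z_1),\rho_f(Z_2),\wt r(\eta)^*\bigr).
\]
If $\xi\in\cH_A^d$, then $w_n\xi\to0$ weakly. Since $\delta\iota_h$ is compact by Step 1, we get $\|\delta\iota_h\xi\|=\|\delta\iota_hw_n\xi\|\to0$. So $\delta$ vanishes on $\cH_A^d\ot\rL^2(\RR)$. The same holds with $Z_1$ and $Z_2$ exchanged.

Take $0\le f_j\le1$ in $C_c(\RR)$ with $f_j=1$ on $[-j,j]$. By the definition of $\cH$, we have $f_j(L)\to1$ strongly on $\cH\ot\rL^2(\RR)$. From now on we restrict all operators to $\cH_A$, and we put
\[
\rho=\bigl(\gamma(g_i)\gamma(g_j)^*\bigr)_{i,j},\qquad\sigma=\sum_i\gamma(g_i)\gamma(g_i)^* .
\]
By (D2) and (D1), for all $0<s<1/2$ and $\eta\in H_0$ we have
\begin{equation}\label{eq:zero}
\delta_s(\rho\ot1,\sigma\ot1,\wt r(\eta)^*)=0=\delta_s(\sigma\ot1,\rho\ot1,\wt r(\eta)^*)\quad\text{on }\cH_A^d\ot\rL^2(\RR).
\end{equation}

\medskip\noindent
\textbf{Step 3: The operators $\rho$ and $\sigma$ implement the same flow.}
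The first identity in \eqref{eq:zero} says that
\[
\wt r(\eta)^*(\rho^s\sigma^{1/2-s}\ot1)=(\rho^s\sigma^{1/2-s}\ot1)C,\qquad\text{where}\quad\wt r(\eta)^*(\sigma^{1/2}\ot1)=(\sigma^{1/2}\ot1)C .
\]
By analyticity, this holds for $0<\operatorname{Re}s<1/2$. Let $s\to\ri t$ and eliminate $C$. The resulting identity between decomposable operators has continuous fibres, so we can evaluate it at $\tau=0$:
\begin{equation}\label{eq:cocycle}
r(\eta)^*\rho^{\ri t}\sigma^{-\ri t}\sigma^{1/2}=\rho^{\ri t}\sigma^{-\ri t}r(\eta)^*\sigma^{1/2}.
\end{equation}
The same is true with $\rho$ and $\sigma$ exchanged.

Let $\cK\subset\cH_A$ be the closure of the range of $\sigma$, which is the closed span of the ranges of the $\gamma(g_i)$. By \eqref{eq:hankel2}, it is invariant under every $r(\eta)^*$. We view $\rho$ as an operator on $\cK^d$. Put $\beta_t=\Ad\sigma^{\ri t}\in\Aut(\bB(\cK))$, and let $T=r(\eta)^*|_\cK$.

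By \eqref{eq:cocycle}, $T$ commutes with $\rho^{\ri t}\sigma^{-\ri t}$ on $\cK^d$. At $t=0$ this says that $T$ commutes with $\supp(\rho)$. The exchanged identity then shows that $T$ commutes with $\sigma^{\ri t}\rho^{-\ri t}$ on all of $\cK^d$. Taken at $-t$, these two commutation relations give
\[
\supp(\rho)\beta_t(T)=\rho^{\ri t}T\rho^{-\ri t}=\beta_t(T)\supp(\rho).
\]
Consequently,
\begin{equation}\label{eq:flow}
\rho^{\ri t}\beta_{t'}(T)=\beta_{t+t'}(T)\rho^{\ri t}\qquad(t,t'\in\RR).
\end{equation}

For $\chi\in\rL^1(\RR)$, write $\beta_\chi=\int\chi(t)\beta_t\,dt$. Let $\cS$ be the set of all $\beta_\chi(r(\eta)^*|_\cK)$ with $\eta\in H_0$ and $\widehat\chi\in C_c^\infty(\RR)$. For $y\in\cS$, the map $t\mapsto\beta_t(y)$ extends to an entire $\cS$-valued function, and $\|\beta_z(y)\|\le ce^{c|\operatorname{Im}z|}$ for some $c$. For $s>0$, put
\[
\cW_s=\{a\in\bB(\cK):ay=\beta_{-\ri s}(y)a\text{ for all }y\in\cS\}.
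\]
These are linear spaces, with $\cW_s\cW_{s'}\subset\cW_{s+s'}$ and $\sigma^s\in\cW_s$. By \eqref{eq:flow}, we have $\rho^{\ri t}y=\beta_t(y)\rho^{\ri t}$ for $y\in\cS$. Continuing analytically to $t=-\ri$ and taking matrix entries, we obtain
\begin{equation}\label{eq:W1}
\gamma(g_i)\gamma(g_j)^*\in\cW_1\qquad(1\le i,j\le d).
\end{equation}
We also have
\begin{equation}\label{eq:roots}
a\in\cW_s,\ a\ge0,\ \lambda>0\quad\Longrightarrow\quad a^\lambda\in\cW_{\lambda s}.
\end{equation}
Indeed, for $y\in\cS$ and $c$ large enough, the function $z\mapsto e^{-cz}(a^zy-\beta_{-\ri sz}(y)a^z)$ is bounded and analytic on $\operatorname{Re}z>0$. It vanishes at the positive integers. These violate the Blaschke condition, so the function is zero.

\medskip\noindent
\textbf{Step 4: A bounded majorant.}
{\em For every matrix $Z$ over $\cD$, there is a positive $\kappa\in\bB(\cH_A)$ such that}
\begin{equation}\label{eq:majorant}
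\gamma(Z)\gamma(Z)^*\le1\ot\kappa,\qquad\|\kappa\|\le8\|Z\|^2,\qquad\sum_{k=1}^lr(Fe_k)^*\,\kappa\,r(Fe_k)\le\kappa,
\end{equation}
{\em the last inequality for every orthonormal family $e_1,\dots,e_l$ in $H_0$.}

Apply Steps 2 and 3 to normalising unitaries $g_1,\dots,g_d$ whose span contains the entries of $Z$. Let $m$ be the number of rows of $Z$, and put $\rho_Z=\gamma(Z)\gamma(Z)^*$. Then $\|\rho_Z\|\le4\|Z\|^2$, and the entries of $\rho_Z$ lie in $\cW_1$ by \eqref{eq:W1}. Choose an integer $p\ge1$ with $m^{2/p}\le2$, and put
\[
a=m\sum_{i=1}^m(\rho_Z^p)_{ii}\in\cW_p,\qquad\kappa=a^{1/p},
\]
extended by zero on $\cK^\perp$. A positive $m\times m$ operator matrix is at most $m$ times its diagonal. So $\rho_Z^p\le1\ot a$, and operator monotonicity gives $\rho_Z\le1\ot\kappa$. Also, $\|\kappa\|\le m^{2/p}\|\rho_Z\|\le8\|Z\|^2$.

For the last inequality, put $T_k=r(Fe_k)^*|_\cK$. By \eqref{eq:hankel2},
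\[
\sum_kT_k\sigma T_k^*=\sum_i\gamma(g_i)\Bigl(\sum_kr(e_k)r(e_k)^*\Bigr)\gamma(g_i)^*\le\sigma .
\]
Douglas's lemma provides $C_k\in\bB(\cK)$ with $T_k\sigma^{1/2}=\sigma^{1/2}C_k$ and $\sum_kC_kC_k^*\le1$. For $y=\beta_\chi(T_k)\in\cS$, we have
\[
\sigma^{1/2}\beta_{\ri/2}(y)=y\sigma^{1/2}=\sigma^{1/2}\beta_\chi(C_k).
\]
As $\sigma$ is injective on $\cK$, it follows that $\beta_{\ri/2}(y)=\beta_\chi(C_k)$. By \eqref{eq:roots}, we have $\kappa^{1/2}\in\cW_{1/2}$, and so $\beta_\chi(T_k)\kappa^{1/2}=\kappa^{1/2}\beta_\chi(C_k)$. Letting $\chi$ run through an approximate identity, we get $T_k\kappa^{1/2}=\kappa^{1/2}C_k$. Hence $\sum_kT_k\kappa T_k^*\le\kappa$, which proves \eqref{eq:majorant}.

\medskip\noindent
\textbf{Step 5: A Haagerup type inequality.}
Let $\mu:\cD\odot\cR\to\bB(\cH_A)$ be the $*$-homomorphism $z\ot y\mapsto\pi_0(z)y$. We claim that if $X\in\cD\odot\cR$ is a polynomial of degree at most $n$ in the $R(\eta)$ with coefficients in $\cD$, then
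\begin{equation}\label{eq:haagerup}
\|\mu(X)\|\le8(n+1)^3\|X\|_{\min}.
\end{equation}

Choose an orthonormal basis $e_1,\dots,e_l$ of a finite dimensional $F$-invariant subspace of $H_0$ containing all the vectors $\eta$ that occur in $X$. For a word $\mathbf i=i_1\cdots i_k$ in $\{1,\dots,l\}$, put
\[
r_{\mathbf i}=r(e_{i_1})\cdots r(e_{i_k}),\qquad r^0_{\mathbf i}=r_0(e_{i_1})\cdots r_0(e_{i_k}),\qquad T_{\mathbf i}=r(Fe_{i_1})^*\cdots r(Fe_{i_k})^* .
\]
The first two relations in \eqref{eq:system} hold both for $r_0$ on $\cF$ and for $r$ on $\cH_A$. Expanding by means of them, we find a single matrix $Z=(z_{\mathbf i,\mathbf k})$ over $\cD$, indexed by words of length at most $n$, such that
\[
X=\sum_{\mathbf i,\mathbf k}z_{\mathbf i,\mathbf k}\ot r^0_{\mathbf i}(r^0_{\mathbf k})^*,\qquad
\mu(X)=\sum_{\mathbf i,\mathbf k}\pi_0(z_{\mathbf i,\mathbf k})\,r_{\mathbf i}r_{\mathbf k}^* .
\]
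Complete $(e_k)$ to an orthonormal basis of $H$. Since left and right creation operators commute,
\[
X-\sum_k(1\ot\ell(e_k))X(1\ot\ell(e_k))^*=\sum_{\mathbf i,\mathbf k}z_{\mathbf i,\mathbf k}\ot r^0_{\mathbf i}P_\Omega(r^0_{\mathbf k})^* .
\]
The operators $r^0_{\mathbf i}P_\Omega(r^0_{\mathbf k})^*$ are matrix units, so $\|Z\|\le2\|X\|_{\min}$.

Next we move $\pi_0(z)$ past the creation operators, one letter at a time. By \eqref{eq:hankel2}, we have $\pi_0(z)r(e_k)=r(e_k)\pi_0(z)+\gamma(z)r(e_k)$ and $\gamma(z)r_{\mathbf j}=T_{\mathbf j}\gamma(z)$. Thus
\[
\mu(X)=\sum_{\mathbf i,\mathbf k}r_{\mathbf i}\,\pi_0(z_{\mathbf i,\mathbf k})\,r_{\mathbf k}^*
+\sum_{\mathbf i,\ \mathbf j\neq\emptyset,\ \mathbf k}r_{\mathbf i}T_{\mathbf j}\,\gamma(z_{\mathbf i\mathbf j,\mathbf k})\,r_{\mathbf k}^* .
\]
Group the terms according to the lengths of the words. For words of a fixed length, the $r_{\mathbf i}$ are isometries with orthogonal ranges. So each of the at most $(n+1)^2$ groups in the first sum has norm at most $\|Z\|$.

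Each of the at most $(n+1)^3$ groups in the second sum is the product of the row $(r_{\mathbf i}T_{\mathbf j})_{\mathbf i,\mathbf j}$, a matrix $\gamma(Z')$ and the contractive column $(r_{\mathbf k}^*)_{\mathbf k}$, where $Z'$ is a submatrix of $Z$. Take $\kappa$ for $Z'$ from Step 4. Iterating the last inequality of \eqref{eq:majorant} gives $\sum_{\mathbf j}T_{\mathbf j}\kappa T_{\mathbf j}^*\le\kappa$ for words $\mathbf j$ of a fixed length. The squared norm of the group is therefore at most
\[
\Bigl\|\sum_{\mathbf i,\mathbf j}r_{\mathbf i}T_{\mathbf j}\,\kappa\,T_{\mathbf j}^*r_{\mathbf i}^*\Bigr\|\le\Bigl\|\sum_{\mathbf i}r_{\mathbf i}\,\kappa\,r_{\mathbf i}^*\Bigr\|\le\|\kappa\|\le8\|Z\|^2 .
\]
Adding up, we get $\|\mu(X)\|\le4(n+1)^3\|Z\|$, which proves \eqref{eq:haagerup}.

The polynomial factor is removed by the usual spectral radius argument (compare \cite{Ha79,CHH88}). Applying \eqref{eq:haagerup} to $(X^*X)^j$ gives
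\[
\|\mu(X)\|^{2j}\le8(2nj+1)^3\|X\|_{\min}^{2j}\qquad\text{for all }j\ge1,
\]
so $\|\mu(X)\|\le\|X\|_{\min}$. It remains to restrict $\mu$ to $\rL^2(M^\omega)\subset\cH_A$.
\end{proof}

\subsection{Reduction to a semicircular subalgebra}

The translates of a central sequence under automorphisms need not commute with each other. As in the quantum central limit theorem \cite{GvW78}, their commutators become negligible once we take normalised sums of independent copies.

\begin{lemma}\label{lem:clt}
Let $Q$ be a von Neumann algebra with separable predual such that $Q_\omega$ is diffuse, and let $\psi$ be a faithful normal state on $Q$. For all finite sets $\Sigma\subset\Aut(Q)$ and $I\subset\ZZ$ and every $\varepsilon>0$, there is $u\in\cU(Q)$ such that
\[
\|[\alpha(u),\psi]\|<\varepsilon,\qquad\|[\alpha(u),u]\|_\psi<\varepsilon,\qquad|\psi(u^k)-e^{-k^2/2}|<\varepsilon\qquad(\alpha\in\Sigma,\ k\in I).
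\]
\end{lemma}

\begin{proof}
The diffuse finite algebra $Q_\omega$ contains a sequence of selfadjoint unitaries that tends to $0$ $\sigma$-weakly. Lifting them and using the separability of $Q_*$, we find selfadjoint unitaries $x_n\in Q$ such that $x_n\to0$ $\sigma$-weakly and $\|[x_n,\chi]\|\to0$ for all $\chi\in Q_*$. Put $x=(x_n)^\omega\in Q_\omega$.

For $m\ge1$, let $\omega_m$ be the ultrafilter on $\NN^m$ given by the iterated limit $\lim_{n_1\to\omega}\cdots\lim_{n_m\to\omega}$. Let $\tau$ be the trace induced by $\psi$ on $Q_{\omega_m}$. For $y=(y_n)^\omega\in Q_\omega$, let $y^{(j)}\in Q_{\omega_m}$ be the class of $(n_1,\dots,n_m)\mapsto y_{n_j}$. Taking the limits one at a time, we see that these $m$ copies of $Q_\omega$ commute with each other and that
\begin{equation}\label{eq:independent}
\tau\bigl(y_1^{(1)}\cdots y_m^{(m)}\bigr)=\psi\bigl(\rE_\omega(y_1)\cdots\rE_\omega(y_m)\bigr)\qquad(y_1,\dots,y_m\in Q_\omega).
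\end{equation}
Put $X=m^{-1/2}\sum_jx^{(j)}$. Since $x^2=1$ and $\rE_\omega(x)=0$, we have $\tau(e^{\ri kX})=\cos(k/\sqrt m)^m$. This tends to $e^{-k^2/2}$ as $m\to\infty$.

Let $\alpha\in\Aut(Q)$. Then $[\alpha(X),X]=m^{-1}\sum_jc^{(j)}$, where $c=[\alpha(x),x]$. As $\rE_\omega$ is tracial, $\rE_\omega(c)=0$, so the $c^{(j)}$ are orthogonal by \eqref{eq:independent}. Hence
\[
\|[\alpha(e^{\ri X}),e^{\ri X}]\|_2\le\|[\alpha(X),X]\|_2\le2/\sqrt m .
\]
Since moreover $\alpha(e^{\ri X})\in Q_{\omega_m}$, we can take $u=\exp(\ri m^{-1/2}\sum_jx_{n_j})$ for $m$ large and a suitable $(n_1,\dots,n_m)$.
\end{proof}

\begin{proposition}\label{prop:conjugate}
Assume that $M$ is of type ${\rm III}_1$, and let $A=W(\xi_0)''$ be as in Theorem \ref{thm:special}. Let $Q\subset M^\omega$ be a subalgebra with expectation and with separable predual such that $Q_\omega$ is diffuse. For every countable subgroup $G\subset\cN_{M^\omega}(Q)$, there is $v\in\cU(M^\omega)$ such that $vGv^*\subset\cN_{M^\omega}(A)$.
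\end{proposition}

\begin{proof}
Choose a faithful normal state on $M^\omega$ that is preserved by a conditional expectation onto $Q$. By (U3), after conjugating $Q$ and $G$, we may assume that this state is $\varphi^\omega$. Then $\|[y,\varphi^\omega]\|=\|[y,\varphi^\omega|_Q]\|$ for all $y\in Q$. For $u\in\cU(M^\omega)$, consider the countably many quantities
\[
\|[gug^*,\varphi^\omega]\|,\qquad\|[gug^*,u]\|_{\varphi^\omega},\qquad|\varphi^\omega(u^k)-e^{-k^2/2}|\qquad(g\in G,\ k\in\ZZ).
\]
By Lemma \ref{lem:clt}, any finite number of them can be made arbitrarily small. Fix lifts of the elements of $G$. By (U1), each quantity is then the limit along $\omega$ of the same expression in the coordinates. So (U4) gives unitaries $u_n\in M$ for which all these limits vanish. The first condition, for $g=1$, shows that $(u_n)\in\cM^\omega(M)$. Put $u=(u_n)^\omega$.

The unitaries $gug^*$, $g\in G$, commute with each other and lie in $(M^\omega)^{\varphi^\omega}$. The abelian von Neumann algebra $B$ that they generate has separable predual and is normalised by $G$. It is diffuse, because the distribution of $u$ has a smooth density. So $B$ is generated by a Haar unitary $w$, and likewise $A$ is generated by a Haar unitary $w_0$. In the ${\rm II}_1$ factor $(M^\omega)^{\varphi^\omega}$, the unitaries $w$ and $w_0$ are approximately unitarily equivalent. Write $w=(w_n)^\omega$, and apply (U4) and (U1) to the quantities $\|[v_n,\varphi]\|$ and $\|v_nw_nv_n^*-w_0\|_\varphi$. We obtain $v\in\cU(M^\omega)$ with $vwv^*=w_0$, and hence $vBv^*=A$.
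\end{proof}

\begin{lemma}\label{lem:separable}
Let $Q$ be a diffuse amenable $\sigma$-finite von Neumann algebra and $G\subset\Aut(Q)$ a countable subgroup. There is a $G$-invariant subalgebra $Q_0\subset Q$, with expectation and with separable predual, such that $(Q_0)_\omega$ is diffuse.
\end{lemma}

\begin{proof}
By \cite[Lemma 2.1]{HU16}, $Q$ has a faithful normal state $\psi$ with diffuse centraliser. Take a Haar unitary $w\in Q^\psi$. Let $Q_0$ be generated by the orbit of $w$ under the countable group generated by $G$ and $\{\sigma_t^\psi:t\in\QQ\}$. Then $Q_0$ has separable predual and is invariant under $G$ and $\sigma^\psi$. So it is with expectation, and hence amenable. It is diffuse, since it contains $\{w\}''$ with expectation.

Write $Q_0$ as the direct sum of an algebra with diffuse centre and countably many factors. The asymptotic centraliser of the first summand contains its centre, so it is diffuse. The other summands are diffuse amenable factors, and such factors are not full \cite{Co74,Co76,Ha87}. Their asymptotic centralisers are therefore diffuse by \cite[Corollary 2.6]{HR15}.
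\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\wt M$ be the free Araki-Woods factor of the direct sum of $U$, the one-dimensional trivial representation and the regular representation. It is of type ${\rm III}_1$ \cite{Sh97}. The inclusions $M\subset\wt M$ and $M^\omega\subset\wt M^\omega$ have state preserving conditional expectations, and $\rL^2(M^\omega)$ is an $M^\omega$-$M$-subbimodule of $\rL^2(\wt M^\omega)$. We may thus replace $M$ by $\wt M$, so that Theorem \ref{thm:special} and Proposition \ref{prop:conjugate} apply.

By Lemma \ref{lem:exact}, it suffices to prove \eqref{eq:main} for $x_1,\dots,x_n\in\cN_{M^\omega}(Q)$ and $y_1,\dots,y_n\in\cP$. Let $G$ be the group generated by the $x_i$. By Lemma \ref{lem:separable}, we may assume that $Q$ has separable predual and that $Q_\omega$ is diffuse. Proposition \ref{prop:conjugate} gives $v\in\cU(M^\omega)$ such that every $vx_iv^*$ normalises $A$. Neither side of \eqref{eq:main} changes when the $x_i$ are replaced by the $vx_iv^*$. The inequality now follows from Theorem \ref{thm:special}.
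\end{proof}

\section{Proofs of Theorem \ref{thm:A} and Corollary \ref{cor:C}}\label{sec:A}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The inclusions $P\subset M\subset M^\omega$ are with expectation, so $\rL^2(P)$ is a $P$-$P$-subbimodule of $\rL^2(M^\omega)$. Since $P$ lies in both $\cN_{M^\omega}(Q)''$ and $M$, Theorem \ref{thm:B} shows that the multiplication map $P\odot P^{\rm op}\to\bB(\rL^2(P))$ is continuous for the minimal norm. Thus $P$ is semidiscrete, and hence amenable \cite{EL77}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
The modular group of $\varphi^\omega$ preserves $Q$, and therefore $\cN_{M^\omega}(Q)''$. It restricts to $\sigma^\varphi$ on $M$. So $P=M\cap\cN_{M^\omega}(Q)''$ is $\sigma^\varphi$-invariant, and it is with expectation by Takesaki's theorem. By Theorem \ref{thm:A}, $P$ is amenable. By the main theorem of \cite{BH16}, every amenable $\sigma^\varphi$-invariant subalgebra of $M$ is contained in $M_{\rm ap}$. If $U$ is weakly mixing, then $M_{\rm ap}=\CC1$.
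\end{proof}

\begin{remark}\label{rem:ultrafilters}
Theorems \ref{thm:A} and \ref{thm:B} remain true if $M^\omega$ is replaced by the ultrapower $M^{\mathcal V}$ along a cofinal ultrafilter $\mathcal V$ on any directed set. See \cite[Section 2]{AHHM20} for these ultrapowers, for which (U2) and Lemma \ref{lem:exact} are unchanged.

Indeed, it suffices to test \eqref{eq:main} for normalising unitaries $x_1,\dots,x_n$ on one vector $y\Omega$, with $y\in M^{\mathcal V}$. By Lemma \ref{lem:separable}, we may assume that $Q$ has separable predual and that $Q_\omega$ is diffuse. Then $M$, $Q$, $y$ and the $x_i$ lie in a subalgebra $N_0\subset M^{\mathcal V}$ that has separable predual and is invariant under the modular group $\sigma$ of $\varphi^{\mathcal V}$. It is enough to embed $N_0$ into $M^\omega$, identically on $M$, preserving the state and with a state preserving expectation.

Choose a countable dense $\QQ[\ri]$-$*$-subalgebra of $N_0$ that consists of elements with compact $\sigma$-spectrum, is invariant under $\sigma_t$ for $t\in\QQ$, and contains a dense subalgebra of $M$. Lift each of its elements $a$ to a bounded family $(a_i)$ whose spectra lie in one compact set, using constant families for the elements of $M$. There are countably many identities that describe the $*$-algebra operations, the maps $\sigma_t$ for $t\in\QQ$, and the values of the state. Choose an index $i_n$ at which the first $n$ of them hold up to $1/n$, where an error $e\in M$ is measured by $\|e\|_\varphi+\|e^*\|_\varphi$. By (U2), the map $a\mapsto(a_{i_n})^\omega$ is a state preserving $*$-homomorphism into $M^\omega$ that intertwines the modular groups at rational times. It extends to the required embedding.
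\end{remark}

\end{document}
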